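\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{hyp}{Assumption}[section]
\newtheorem{rmq}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LP}{{L^2(\mathbb{P})}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title{Almost sure asymptotic completeness for Coulomb systems in a noisy electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An atom placed in an electric field which keeps fluctuating is expected to lose all its electrons. Completeness of scattering under such random forcing has been proved for one particle in a short range potential. In this article, we consider any number of particles with Coulomb interactions. The field is the sum of an arbitrary bounded function of time and of an arbitrarily weak white or Markovian noise. This includes the phase diffusion model of a laser, with any polarization. We prove that, almost surely, the wave operators exist without long range correction and are unitary, and that every state is totally ionized. The mean square convergence has a polynomial rate, uniform in the initial state. For a nondegenerate noise this rate is $1/t$, which is optimal for hydrogen.

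\medskip\noindent
\textbf{MSC2020 subject classifications}: 81U10, 35Q41, 60H25, 81V45.
\end{abstract}

\section{Introduction}
No source of light is perfectly monochromatic. The phase of a laser diffuses, and stray fields add their own fluctuations. These effects change the ionization of atoms, especially at large times, and they have been studied through reduced models and simulations \cite{EA,SR}. Physically, the noise should eventually destroy every bound state, after which the particles are carried away by the field. In mathematical terms, one asks whether the wave operators exist and are unitary. Our aim is to answer this question for general Coulomb systems.

\medskip
Without a field, $N$-body asymptotic completeness is due to Sigal and Soffer \cite{SS} and, for long range forces, to Derezi\'nski \cite{De}. It also holds in a constant field \cite{HMS} and in a periodic field with nonzero mean \cite{Ad}. For an oscillating field with zero mean, the two-body problem was solved in \cite{KY}. The many-body problem is recorded as open, even for short range forces, in the recent work of Skibsted \cite{Sk}. The absence of bound states is a separate difficulty. Complete ionization of hydrogen was obtained in \cite{CLT} for a class of localized periodic forcings, and strong pulses are treated in \cite{FPS}.

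The study of random forcing started with Pillet \cite{P1,P2}, who proved that the wave operators are almost surely unitary for one particle in a short range Markovian potential. Cheremshantsev \cite{Ch} extended this to a potential in Brownian motion which decays like $|x|^{-5/2}$. Beceanu and Soffer obtained averaged Strichartz estimates for a potential of class $L^{3/2,1}$ in sufficiently fast Brownian motion \cite{BS1}, and for Markovian potentials in $L^1\cap L^\infty$ \cite{BS2}. These works are the closest to ours. They deal with one particle, and their hypotheses exclude the Coulomb potential. To our knowledge, completeness in a noisy electric field was not known even for hydrogen.

Three difficulties appear in our setting. The energy is not conserved and there is no Floquet operator, so Mourre theory is not available. Moreover, a bound cluster may be hit at any time by the other particles. Finally, for a linearly polarized field, Cook's method does not give the uniform estimate that we need. We first show that the system is ionized in time average, by a quantitative version of the usual induction over clusters. This step uses the dissipation of the averaged density matrix, an idea of Pillet. We then show that a state which has been left to the noise for a long time is unlikely to collide again. Both estimates are uniform in the initial state, so that a renewal argument can combine them.

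\subsection{Presentation of the model}
We consider $N$ particles in $\R^3$, with masses $m_j>0$ and charges $q_j\in\R$, possibly in the presence of fixed nuclei. In the dipole approximation, the wave function solves
\begin{equation}\label{eq}
i\partial_t u=\Big(H-E(t)\cdot\sum_{j=1}^N q_jx_j\Big)u,\qquad
H=-\sum_{j=1}^N\frac{\Delta_{x_j}}{2m_j}+\sum_{\alpha}V_\alpha(x_\alpha).
\end{equation}
The index $\alpha$ runs over a finite set of \emph{pairs}. For a pair of particles, $x_\alpha=x_j-x_k$ and we set $\lambda_\alpha=q_j/m_j-q_k/m_k$. For a particle and a nucleus located at $y_\alpha$, $x_\alpha=x_j-y_\alpha$ and $\lambda_\alpha=q_j/m_j$. The pair is called \emph{driven} if $\lambda_\alpha\neq0$. We fix a constant $A>0$, of any size.

\begin{hyp}\label{hypV}
Each $V_\alpha$ is real and of class $C^1$ on $\R^3\setminus\{0\}$, with $|V_\alpha(y)|\leq A|y|^{-1}$ and $|\nabla V_\alpha(y)|\leq A|y|^{-2}$.
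\end{hyp}

\begin{hyp}\label{hypE}
The field is $E=E_0+E^\#$, where $E_0$ is deterministic and measurable with $|E_0|\leq A$, and where the noise $E^\#$ is of one of the following types.
\begin{itemize}
\item[(W)] $E^\#=\Sigma\dot W$ in the Stratonovich sense, where $W$ is a Brownian motion in $\R^3$ and $\Sigma$ is a nonzero real $3\times3$ matrix. We set $\cE=\Ran\Sigma$.
\item[(M)] $E^\#(t)=F(\xi_t)$, where $\xi$ is a time homogeneous c\`adl\`ag Markov process on a Polish space, started at any point, with invariant probability $\mu$. Its transition kernel satisfies $P_t(\xi,\cdot)\leq C_t\mu$ for all $\xi$ and $t>0$, and there is $\gamma>0$ such that $\|P_tf\|_{L^2(\mu)}\leq e^{-\gamma t}\|f\|_{L^2(\mu)}$ for all centered $f$. The function $F$ is Borel, bounded, centered and nonzero in $L^2(\mu;\R^3)$. We denote by $\cE$ the range of its covariance matrix.
\end{itemize}
\end{hyp}
The \emph{rank} of the noise is $\nu=\dim\cE\in\{1,2,3\}$. Case (M) contains all irreducible finite Markov chains, and in particular telegraph noise. It also contains the phase diffusion model
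\[
E(t)=\mathrm{Re}\big(\mathbf{e}\,e^{i\xi_t}\big),\qquad d\xi_t=\omega\,dt+\sigma\,dW_1(t)\ \text{ on }\R/2\pi\mathbb{Z},
\]
for any $\mathbf e\in\mathbb{C}^3\setminus\{0\}$, $\omega\in\R$ and $\sigma>0$. Here $\nu=1$ for linear polarization and $\nu=2$ otherwise.

\medskip
The main result is stated in Section \ref{notation}. In Section \ref{reg}, we construct the propagator and prove ionization in time average. Section \ref{conv} contains the proof of the main result, first for regular potentials and then for singular ones. The optimality of the rate is shown in Section \ref{opt}. Four technical lemmas are proved in Section \ref{app}.

\subsection{Notation and main result}\label{notation}
We equip $X=\R^{3N}$ with the scalar product $\sum_jm_jx_j\cdot x_j'$ and write $p=-i\nabla$. The operator in \eqref{eq} becomes
\begin{equation}\label{abstractH}
\tfrac12p^2+\sum_\alpha V_\alpha(x_\alpha)-JE(t)\cdot x,\qquad Jy=(q_jy/m_j)_{j\leq N}.
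\end{equation}
After multiplying $x_\alpha$, $y_\alpha$ and $\lambda_\alpha$ by a positive constant and rescaling $V_\alpha$, we have
\begin{equation}\label{geom}
x_\alpha=\pi_\alpha x-y_\alpha,\qquad \pi_\alpha\pi_\alpha^*=I_3,\qquad \pi_\alpha J=\lambda_\alpha I_3,
\end{equation}
with linear maps $\pi_\alpha:X\to\R^3$. We call \emph{system} any operator \eqref{abstractH} on a Euclidean space $X$ which satisfies \eqref{geom} and Assumptions \ref{hypV} and \ref{hypE}.

The norm of $L^2(X)$ is denoted by $\|\cdot\|$. We set $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\phi\|_*=\|\phi\|_{H^2}+\||x|\phi\|$. We fix an even smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

The positive constants $C$, $c$ and $\delta$ may change from line to line. They depend on the data in \eqref{geom}, on $A$, on fixed cut-off functions, and on $\Sigma$ or $(P_t,F)$. They do not otherwise depend on the potentials, on $E_0$, on $\xi_0$ or on the initial state. Let $(\F_t)$ be the filtration of the noise. By the Markov property, an estimate proved from time $0$ for a deterministic state therefore holds from any time $s$, conditionally on $\F_s$, for an $\F_s$-measurable state. We use this fact freely.

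The momentum and the displacement given by the field are described by
\[
b_{s,t}=\int_s^tE(r)\,dr,\qquad a_{s,t}=\int_s^tb_{s,r}\,dr,\qquad
G_{s,t}=e^{-\frac i2\int_s^t|Jb_{s,r}|^2dr}\,e^{iJb_{s,t}\cdot x}\,e^{-iJa_{s,t}\cdot p}.
\]
Following Avron and Herbst \cite{AH}, the propagator of \eqref{eq} is $U(t,s)=G_{s,t}\widetilde U(t,s)$, where $\widetilde U(\cdot,s)$ is generated by
\begin{equation}\label{KH}
\tfrac12p^2+\sum_\alpha V_\alpha(x_\alpha+\lambda_\alpha a_{s,t}).
\end{equation}
Its construction is recalled in Section \ref{exist}. Removing the driven pairs gives the comparison dynamics
\[
U_0(t,s)=G_{s,t}e^{-i(t-s)H_0},\qquad H_0=\tfrac12p^2+\sum_{\lambda_\alpha=0}V_\alpha(x_\alpha).
\]
For an atom, $H_0$ describes the electrons with their mutual repulsion and without the nucleus. We write $U(t)=U(t,0)$, $U_0(t)=U_0(t,0)$ and $\Omega(t)=U(t)^*U_0(t)$.

\begin{theorem}\label{main}
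Under Assumptions \ref{hypV} and \ref{hypE}, almost surely, $\Omega(t)$ converges strongly as $t\to\infty$ to a unitary operator $\Omega$. Moreover, for all $\psi\in L^2(X)$ and $T\geq2$,
\begin{equation}\label{rate}
\E\sup_{t\geq T}\big\|U(t)\psi-U_0(t)\Omega^*\psi\big\|^2\leq C\,\cR(T)^2\|\psi\|^2,\qquad
\cR(T)^2=\begin{cases}T^{-1}&\text{if }\nu=3,\\ T^{-1}\log T&\text{if }\nu=2,\\ T^{-\delta}&\text{if }\nu=1,\end{cases}
\end{equation}
for some $\delta\in(0,1]$.
\end{theorem}

\begin{cor}\label{ion}
\emph{(i)} For every driven pair $\alpha$, every $R\geq1$ and $t\geq4$,
\[
\E\big\|\one_{|x_\alpha|\leq R}\,U(t)\psi\big\|^2\leq C\big(\cR(t)^2+(Rt^{-3/2})^\nu\big)\|\psi\|^2 .
\]
\emph{(ii)} Assume that all the $q_j$ are nonzero and that the $V_\alpha$ are the Coulomb interactions between the charges. Then, almost surely, $\|\one_{|x_\alpha|\leq R}\,U(t)\psi\|\to0$ for all $\psi$, all $R$ and all pairs $\alpha$, driven or not.
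\end{cor}

\begin{rmq}
The uniformity in $\psi$ is an effect of the noise. For a deterministic field, the operator $\one_{|x_\alpha|\leq R}\,U(t)$ has norm $1$ at all times. Since all the propagators commute with the permutations of identical particles, the results also hold for fermions and bosons.
\end{rmq}

\section{The regularized equation}\label{reg}
A system is called \emph{regular} if its potentials are smooth and bounded together with all their derivatives. In this section, we prove estimates for regular systems whose constants do not depend on this regularity.

\subsection{Existence and a priori estimates}\label{exist}
For a regular system, $\widetilde U$ is given by the Dyson series. It preserves the Schwartz space, with bounds on finite time intervals which do not depend on the path of the field. We may thus use the Heisenberg equations and the It\^o formula for Schwartz data, and extend the resulting estimates by density. The proofs of the four lemmas below are postponed to Section \ref{app}.

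\begin{lemma}\label{local}
Consider a regular system, $s\geq0$ and $T\geq1$. For every path of the field, every pair $\alpha$, every $y\in\R^3$ and every unit vector $e\in\R^3$,
\begin{equation}\label{kato}
\int_s^{s+T}\big\||x_\alpha-y|^{-1}U(t,s)\psi\big\|^2+\big\||x_\alpha\wedge e|^{-1/2}U(t,s)\psi\big\|^2\,dt\leq CT\|\psi\|^2.
\end{equation}
Moreover, for $r,t\in[s,s+T]$,
\begin{equation}\label{moment}
\|\langle x\rangle U(r,t)\phi\|\leq CM_{s,T}\|\phi\|_*,\qquad M_{s,T}=T^2+T\sup_{s\leq r\leq s+T}|b_{s,r}|,
\end{equation}
and $\E M_{s,T}^2\leq CT^4$.
\end{lemma}

Let $V$ satisfy Assumption \ref{hypV} and let $0<\epsilon\leq1/4$. Cutting off and mollifying, we obtain a smooth $V^\epsilon$, supported in $\{\epsilon\leq|y|\leq1/\epsilon\}$, which satisfies Assumption \ref{hypV} with the constant $CA$ and
\begin{equation}\label{approx}
|V(y)-V^\epsilon(y)|\leq C\epsilon(1+|y|^{-2}).
\end{equation}
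If the potentials of two regular systems differ by at most the right hand side of \eqref{approx}, the Duhamel formula, the Cauchy--Schwarz inequality and \eqref{kato} give
\begin{equation}\label{stab}
\|U(t,s)-U'(t,s)\|_{L^2\to L^2}\leq C\epsilon(1+|t-s|).
\end{equation}
Hence the regularized propagators converge in norm, and their limit is the propagator $U$ of the singular system. By Hardy's inequality, the same argument shows that any solution of \eqref{KH} which is locally bounded in $H^1$ is given by this limit. This applies in particular to $e^{-itH_0}$.

The next lemma bounds the time spent near a hyperplane with a large normal velocity. For a unit vector $n\in X$ and $v\geq1$, we write $z=n\cdot x$, $w=n\cdot p$ and $k_v=k(w/v)$. We also set $g_\epsilon(y)=1/\max(|y|,\epsilon)$ for $\epsilon\geq0$.

\begin{lemma}\label{flux}
\emph{(i)} If $V\in C^1(\R^3)$ satisfies $|V|\leq Cg_\epsilon$ and $|\nabla V|\leq Cg_\epsilon^2$, and if $k\in C_c^\infty(\R)$, then
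\begin{equation}\label{comm}
|\langle\phi,[V(x_\alpha),k_v]\phi'\rangle|\leq Cv^{-1}\|g_\epsilon(x_\alpha)\phi\|\,\|g_\epsilon(x_\alpha)\phi'\|.
\end{equation}
\emph{(ii)} Let $k\in C_c^\infty(\R\setminus\{0\})$ be real, or let $k=1-\chi$. For a regular system, $f\in L^2(\R)$ and $T\geq1$,
\begin{equation}\label{fluxeq}
\E\int_0^T\|f(z)k_vU(t)\psi\|^2dt\leq C\|f\|_{L^2}^2\big(v^{-1}+Tv^{-2}\big)\|\psi\|^2.
\end{equation}
\end{lemma}

The randomness enters through the last two lemmas. We denote by $a^\#_t,b^\#_t\in\cE$ the contributions of $E^\#$ to $a_{0,t}$ and $b_{0,t}$.

\begin{lemma}\label{spread}
Let $\Phi$ and $\Psi$ be nonnegative Lipschitz functions on $\cE$ and $\cE^2$. For $t\geq1$,
\[
\E\Phi(a^\#_t)\leq Ct^{-3\nu/2}\|\Phi\|_{L^1}+Ce^{-ct}\Lip\Phi,\qquad
\E\Psi(a^\#_t,b^\#_t)\leq Ct^{-2\nu}\|\Psi\|_{L^1}+Ce^{-ct}\Lip\Psi.
\]
\end{lemma}

\begin{lemma}\label{overlap}
Consider a regular system with at least one driven pair. For every Schwartz function $\phi$ and $T\geq1$,
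\[
\frac1T\int_0^T\E|\langle\phi,U(t)\psi\rangle|^2dt\leq CT^{-1/8}\|\phi\|_*^2\|\psi\|^2.
\]
\end{lemma}

\subsection{Ionization in time average}
Lemma \ref{overlap} only says that the particles do not all stay in a bounded region. We now prove that each driven pair is broken, whatever the other particles do.

\begin{proposition}\label{mean}
For a regular system, a driven pair $\alpha$, $\|\psi\|=1$ and $T\geq1$,
\[
\E\int_0^T\big\||x_\alpha|^{-1/2}U(t)\psi\big\|^2dt\leq CT^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Let $u(t)=U(t)\psi$ and $X_\beta=\Ran\pi_\beta^*$. We call \emph{cluster} a subspace $Y\subset X$ which is a sum of spaces $X_\beta$, at least one of which comes from a driven pair. Let $x_Y$ be the orthogonal projection of $x$ on $Y$. We claim that, for each cluster,
\begin{equation}\label{HY}
\frac1T\int_0^T\E\|\langle x_Y\rangle^{-1}u(t)\|\,dt\leq CT^{-\delta}.
\end{equation}
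There are finitely many clusters. We argue by downward induction and assume that \eqref{HY} holds, with some $\delta\leq1$, for all clusters $Y'\supsetneq Y$. This assumption is empty for the largest cluster. The proof has three steps.
\begin{enumerate}
\item We compare the evolution with that of the isolated cluster, and deduce that a given internal state is rarely occupied.
\item We sum over the internal states, which gives \eqref{HY}.
\item We take the Coulomb singularity into account.
\end{enumerate}

\paragraph{Step 1.} For a Schwartz function $\phi$ on $Y$, let $\phi^*:L^2(X)\to L^2(Y^\perp)$ be the partial scalar product with $\phi$. Let $U_Y$ be the propagator in which only the $V_\beta$ with $X_\beta\subset Y$ are kept. It factorizes as $U^Y\otimes U^\perp$, where $U^Y$ is the propagator of a regular system on $Y$ with a driven pair. Let $1\leq L\leq T$. Expanding $u(s)$ in an orthonormal basis of $L^2(Y^\perp)$ and applying Lemma \ref{overlap} to each component, we get
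\begin{equation}\label{isolated}
\frac1L\int_s^{s+L}\E\|\phi^*U_Y(t,s)u(s)\|\,dt\leq CL^{-1/16}\|\phi\|_*.
\end{equation}
For $s\leq t\leq s+L$, the Duhamel formula reads
\[
u(t)-U_Y(t,s)u(s)=-i\sum_{X_\beta\not\subset Y}\int_s^tU_Y(t,r)V_\beta u(r)\,dr.
\]
Fix $0<\rho\leq1$. On $\{|x_\beta|\leq\rho\}$ we have $|V_\beta|\leq A\rho|x_\beta|^{-2}$. By duality and \eqref{kato}, applied to $U$ and to $U_Y$, this region contributes at most $C\rho L$ in norm. On the complement,
\[
\langle x_Y\rangle^{-1}|V_\beta|\leq C\rho^{-1}\langle x_{Y'}\rangle^{-1},\qquad Y'=Y+X_\beta\supsetneq Y.
\]
Moreover, by \eqref{moment}, for any $h\in L^2(X)$,
\[
\|\phi^*U_Y(t,r)h\|=\|(U^Y(r,t)\phi)^*h\|\leq CM_{s,L}\|\phi\|_*\|\langle x_Y\rangle^{-1}h\|.
\]
Therefore
\[
\|\phi^*u(t)\|\leq\|\phi^*U_Y(t,s)u(s)\|+C\|\phi\|_*\Big(\rho L+\frac{M_{s,L}}{\rho}\sum_{Y'\supsetneq Y}\int_s^{s+L}\|\langle x_{Y'}\rangle^{-1}u(r)\|\,dr\Big).
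\]
Since $\|u\|=1$, we have $\E(M_{s,L}\|\langle x_{Y'}\rangle^{-1}u\|)\leq CL^2(\E\|\langle x_{Y'}\rangle^{-1}u\|)^{1/2}$. We take expectations and average over $t\in[s,s+L]$ and $s\in[0,T]$. Using \eqref{isolated} and the induction hypothesis on $[0,2T]$, we obtain
\[
\frac1T\int_0^T\E\|\phi^*u(t)\|\,dt\leq C\|\phi\|_*\Big(\frac LT+L^{-1/16}+\rho L+\rho^{-1}L^3T^{-\delta/2}\Big).
\]
The choice $\rho=L^{-2}$, $L=T^{\delta/12}$ gives, with $\delta'=\delta/192$,
\begin{equation}\label{onestate}
\frac1T\int_0^T\E\|\phi^*u(t)\|\,dt\leq C\|\phi\|_*T^{-\delta'}.
\end{equation}

\paragraph{Step 2.} Let $z_1,\dots,z_d$ be orthonormal coordinates on $Y$, with momenta $w_1,\dots,w_d$. Take a real Schwartz function $\theta$ with $\theta(0)=1$, whose Fourier transform is supported in $[-1,1]$. For $R\geq1$, set $\theta_R=\prod_i\theta(z_i/R)$ and $\phi_\eta=e^{i\eta\cdot x_Y}\theta_R$. By the Plancherel theorem,
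\[
\|\theta_Ru\|^2=(2\pi)^{-d}\int_Y\|\phi_\eta^*u\|^2d\eta .
\]
On the cube $\max_i|\eta_i|\leq3R$, we have $\|\phi_\eta\|\|\phi_\eta\|_*\leq CR^{d+2}$ and we use \eqref{onestate}. Multiplication by $\theta_R$ shifts each $w_i$ by at most $1$. Hence the region $|\eta_i|>3R$ contributes at most $C\|\theta(z_i/R)(1-\chi(w_i/R))u\|^2$, to which we apply \eqref{fluxeq}. This yields
\[
\frac1T\int_0^T\E\|\theta_Ru\|^2dt\leq C\big(R^{2d+2}T^{-\delta'}+T^{-1}+R^{-1}\big).
\]
Since $\langle x_Y\rangle^{-1}\leq|\theta_R|+C/R$, the choice $R=T^{\delta'/(2d+3)}$ proves \eqref{HY} for $Y$, with a smaller $\delta$.

\paragraph{Step 3.} For $Y=X_\alpha$ and $0<\rho\leq1$,
\[
\||x_\alpha|^{-1/2}u\|^2\leq\rho\||x_\alpha|^{-1}u\|^2+C\rho^{-1}\|\langle x_Y\rangle^{-1}u\|.
\]
We conclude by \eqref{kato} and \eqref{HY}, with $\rho=T^{-\delta/2}$.
\end{proof}

\section{Mean square and almost sure convergence of the wave operators}\label{conv}
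We measure the effect of the driven pairs after time $T$ by the random seminorm
\[
D_T(\phi)=\sup_{t\geq T}\|U(t,T)\phi-U_0(t,T)\phi\|\leq2\|\phi\|.
\]
By unitarity,
\begin{equation}\label{DT}
D_T(U_0(T)\psi)=\sup_{t\geq T}\|(\Omega(t)-\Omega(T))\psi\|,\qquad
D_T(U(T)\psi)=\sup_{t\geq T}\|(\Omega(t)^*-\Omega(T)^*)\psi\|.
\end{equation}
We bound these two quantities for regular systems, and then remove the regularization.

\subsection{The regular case}
Let $u$ and $u_0$ evolve under $U$ and $U_0$, and assume that they coincide at time $s$. Differentiating $\langle u,u_0\rangle$, we get
\begin{equation}\label{twosided}
\sup_{s\leq t\leq s'}\|u(t)-u_0(t)\|^2\leq2\sum_{\lambda_\alpha\neq0}\int_s^{s'}|\langle u,V_\alpha u_0\rangle|\,dt .
\end{equation}

\subsubsection{Convergence of the direct wave operator}
\begin{proposition}\label{direct}
For a regular system, $\|\psi\|=1$ and $T\geq2$, we have $\|D_T(U_0(T)\psi)\|_\LP\leq C\cR(T)$.
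\end{proposition}

\begin{proof}
Let $u_0(t)=U_0(t)\psi$. We may assume $T\geq4$. Since $\sum_{j\geq0}\cR(2^jT)\leq C\cR(T)$, by \eqref{DT} it is enough to bound the supremum over $t\in[T,2T]$. We set $\epsilon=T^{-3/2}$ and replace each driven $V_\alpha$ by $V_\alpha^\epsilon$. This gives another regular system, with propagator $U'$ and with the same $U_0$. By \eqref{stab}, the error is at most $CT^{-1/2}$. It remains to compare $u_0$ with $u(t)=U'(t,T)u_0(T)$ on $[T,2T]$. Note that, up to a phase,
\begin{equation}\label{shift}
u_0(t)=e^{iJb^\#_t\cdot x}e^{-iJa^\#_t\cdot p}\phi_t,
\end{equation}
where $\phi_t$ is a deterministic unit vector. All time integrals below are over $[T,2T]$.

\paragraph{The case $\nu\geq2$.} We apply Lemma \ref{spread} to $\Phi(a)=\|V_\alpha^\epsilon(x_\alpha+\lambda_\alpha a)\phi_t\|^2$. Its Lipschitz constant is bounded by a power of $T$, and
\[
\|\Phi\|_{L^1}\leq C\sup_{y\in\R^3}\int_\cE|V^\epsilon_\alpha(y+a)|^2da\leq\begin{cases}C\log T&\text{if }\nu=2,\\ CT^{3/2}&\text{if }\nu=3.\end{cases}
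\]
Thus $\E\|V^\epsilon_\alpha u_0(t)\|^2\leq CT^{-2}\cR(T)^2$. The result follows from Cook's inequality $\sup\|u-u_0\|\leq\sum_{\lambda_\alpha\neq0}\int\|V^\epsilon_\alpha u_0\|\,dt$.

\paragraph{The case $\nu=1$.} We use \eqref{twosided} instead. Fix a driven pair $\alpha$ and a unit vector $e\in\cE$. We write $V=V^\epsilon_\alpha(x_\alpha)$, $n=\pi_\alpha^*e$ and $w=n\cdot p$.

Let $g$ be a function on $\R^3$ whose supremum and Lipschitz constant are bounded by a fixed power of $T$, and set $g_\perp(y)^2=\int_\R g(y+\tau e)^2d\tau$. We claim that, for $k\in C_c^\infty(\R)$, $v\geq1$ and $t\in[T,2T]$,
\begin{equation}\label{free}
\E\|g(x_\alpha)k_vu_0(t)\|^2\leq CvT^{-2}\|g_\perp(x_\alpha)u_0(t)\|^2+Ce^{-cT}.
\end{equation}
Indeed, by \eqref{shift}, the left hand side is $\E\Psi(a^\#_t,b^\#_t)$, where
\[
\Psi(a,b)=\big\|g(x_\alpha+\lambda_\alpha a)\,k\big((w+\lambda_\alpha e\cdot b)/v\big)\phi_t\big\|^2.
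\]
We integrate first in $a$ and then in $b$. Since $g_\perp(x_\alpha)$ commutes with $w$, we find $\|\Psi\|_{L^1}=Cv\|g_\perp(x_\alpha)\phi_t\|^2$. This norm is unchanged when $\phi_t$ is replaced by $u_0(t)$, so that Lemma \ref{spread} gives \eqref{free}.

Let $f$ be the multiplication by $f_T(e\cdot x_\alpha)$, where $f_T(z)=\min(T^{3/4},|z|^{-1/2},T^{3/4}|z|^{-1})$. Then $|V|\leq Cf^2$ and $\|f_T\|_{L^2}^2\leq C\log T$. We apply \eqref{free} to $g(y)=f_T(e\cdot y)$, and also to $g=g_\epsilon$, for which $g_\perp(y)^2\leq\pi/|y\wedge e|$. With \eqref{kato}, this gives
\begin{equation}\label{free2}
\E\int\|fk_vu_0\|^2dt\leq\frac{Cv\log T}{T},\qquad \E\int\|g_\epsilon(x_\alpha)k_vu_0\|^2dt\leq\frac{Cv}{T}.
\end{equation}
Let $\delta\leq1$ be the exponent of Proposition \ref{mean} for $U'$. We set $v_0=T^{\delta/2}$ and choose $v_1\in[T^4,2T^4)$ of the form $2^jv_0$. With $k=\chi-\chi(2\,\cdot)$, we decompose $u_0$ by means of
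\[
1=\chi_{v_0}+\sum_{v=2v_0,4v_0,\dots,v_1}k_v+(1-\chi_{v_1}).
\]
For the low velocities, Proposition \ref{mean} and \eqref{free2} give
\[
\E\int|\langle u,V\chi_{v_0}u_0\rangle|\,dt\leq C\big(T^{1-\delta}\big)^{1/2}\Big(\frac{v_0\log T}{T}\Big)^{1/2}=CT^{-\delta/4}(\log T)^{1/2}.
\]
For the high velocities, we use $\|fu\|\leq T^{3/4}$ and \eqref{fluxeq} for $u_0$:
\[
\E\int|\langle u,V(1-\chi_{v_1})u_0\rangle|\,dt\leq CT^{5/4}\big(T^{-4}\log T\big)^{1/2}\leq CT^{-1/2}.
\]
For the other terms, we take a real $\tilde k\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on the support of $k$. Then $Vk_v=\tilde k_vVk_v+[V,\tilde k_v]k_v$, and by \eqref{comm},
\[
|\langle u,Vk_vu_0\rangle|\leq C\|f\tilde k_vu\|\,\|fk_vu_0\|+Cv^{-1}\||x_\alpha|^{-1}u\|\,\|g_\epsilon(x_\alpha)k_vu_0\|.
\]
We use \eqref{fluxeq} and \eqref{kato} for $u$, and \eqref{free2} for $u_0$. This leads to
\[
\E\int|\langle u,Vk_vu_0\rangle|\,dt\leq C\log T\Big(\frac1v+\frac T{v^2}\Big)^{1/2}\Big(\frac vT\Big)^{1/2}+Cv^{-1/2}\leq C\big(T^{-1/2}+v^{-1/2}\big)\log T.
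\]
There are at most $C\log T$ values of $v$, all larger than $v_0$. Summing the above bounds in \eqref{twosided}, we obtain $\E\sup_{[T,2T]}\|u-u_0\|^2\leq CT^{-\delta/5}$. This is the result, after renaming $\delta$.
\end{proof}

\subsubsection{Convergence of the inverse wave operator}
\begin{proposition}\label{inverse}
For a regular system, $\|\psi\|=1$ and $T\geq2$, we have $\|D_T(U(T)\psi)\|_\LP\leq C\cR(T)$.
\end{proposition}

\begin{proof}
Let $u(t)=U(t)\psi$. We first show that a fixed part of the state escapes in a bounded time, and then we iterate.

\paragraph{Step 1.} We claim that there is a constant $S$ such that, for each choice of $\psi$, $E_0$ and $\xi_0$, some deterministic time $s\in[0,S]$ satisfies
\begin{equation}\label{half}
\|D_s(u(s))\|_\LP\leq1/2.
\end{equation}
Let $2\leq L\leq S$ and $u_0(t)=U_0(t,s)u(s)$. By the triangle inequality,
\[
D_s(u(s))\leq\sup_{s\leq t\leq s+L}\|u(t)-u_0(t)\|+D_{s+L}(u_0(s+L)).
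\]
By Proposition \ref{direct}, applied from time $s$, the last term has norm at most $C\cR(L)$ in $\LP$. We fix $L$ so that this is at most $1/4$. Averaging over $s\in[0,S]$ and using Proposition \ref{mean}, we find $s$ such that
\[
\sum_{\lambda_\alpha\neq0}\E\int_s^{s+L}\||x_\alpha|^{-1/2}u\|^2dt\leq CLS^{-\delta}.
\]
By \eqref{kato}, the same integral for $u_0$ is at most $CL$. Hence \eqref{twosided} gives $\E\sup_{[s,s+L]}\|u-u_0\|^2\leq CLS^{-\delta/2}$, and \eqref{half} holds when $S$ is large enough.

\paragraph{Step 2.} Let $\beta(T)\leq2$ be the supremum of $\|D_T(U(T)\psi)\|_\LP$ over all unit vectors $\psi$ and all admissible $E_0$ and $\xi_0$. For $T\geq2S$, and with $s$ as above, we write $u(T)=u_0(T)+h$. The remainder $h$ is $\F_T$-measurable and $\|h\|\leq D_s(u(s))$. The second identity in \eqref{DT}, written from time $T$, shows that $D_{2T}(U(2T,T)\phi)\leq2D_T(\phi)$ for all $\phi$. Thus
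\[
D_{2T}(u(2T))\leq2D_T(u_0(T))+D_{2T}(U(2T,T)h).
\]
For the first term, we condition on $\F_s$ and use Proposition \ref{direct}, noting that $T-s\geq T/2$. For the second, we condition on $\F_T$ and use the definition of $\beta$ and \eqref{half}. We obtain
\[
\beta(2T)\leq C\cR(T)+\tfrac12\beta(T).
\]
Since $\cR(T)\leq\sqrt2\,\cR(2T)$, the ratio $\beta/\cR$ at $2T$ is at most $C$ plus $2^{-1/2}$ times its value at $T$. It is bounded on $[2,4S]$, hence on $[2,\infty)$.
\end{proof}

\subsection{The singular case}
\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{stab}, the regularized propagators converge uniformly on bounded time intervals. The constants in Propositions \ref{direct} and \ref{inverse} do not depend on the regularization. We pass to the limit with the suprema restricted to $[T,T']$ and then let $T'\to\infty$. Both propositions therefore hold for every system.

By \eqref{DT}, the oscillations of $\Omega(t)\psi$ and $\Omega(t)^*\psi$ on $[T,\infty)$ tend to zero in $\LP$. They are nonincreasing in $T$, so they tend to zero almost surely. Letting $\psi$ run over a countable dense set, we see that $\Omega(t)$ and $\Omega(t)^*$ almost surely converge strongly. The two limits are isometries and are adjoint to each other. Hence $\Omega$ is unitary. Finally, for $t\geq T$,
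\[
\|U(t)\psi-U_0(t)\Omega^*\psi\|=\|\Omega(t)^*\psi-\Omega^*\psi\|\leq2D_T(U(T)\psi),
\]
which gives \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ion}]
For (i), we replace $U(t)\psi$ by $U_0(t,t/2)U(t/2)\psi$. The error is at most $D_{t/2}(U(t/2)\psi)$. We then condition on $\F_{t/2}$, use \eqref{shift}, and apply Lemma \ref{spread} to a function of the form $\Phi(a)=\|\chi(|x_\alpha+\lambda_\alpha a|/R)\phi\|^2$.

For (ii), by Theorem \ref{main}, it is enough to prove that $\|\one_{|x_\alpha|\leq R}U_0(t)\phi\|\to0$ for every path and for $\phi$ in a total set.

Let $\alpha$ be driven. The space $X_0=\Ran J$ has dimension three, and $\pi_\alpha$ is injective on it. The potentials in $H_0$ do not depend on the component of $x$ in $X_0$, which thus evolves freely. For $\phi=\phi_1\otimes\phi_2\in L^2(X_0)\otimes L^2(X_0^\perp)$, the dispersive estimate in $X_0$ gives
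\[
\sup_{y\in\R^3}\|\one_{|x_\alpha-y|\leq R}\,e^{-itH_0}\phi\|^2\leq CR^3t^{-3}\|\phi_1\|_{L^1}^2\|\phi_2\|^2.
\]
This is sufficient, since $G_{0,t}$ only translates $x_\alpha$.

If $\alpha$ is not driven, $G_{0,t}$ commutes with $x_\alpha$. Particles with the same ratio $q_j/m_j$ repel each other, so the potential of $H_0$ is $V=\sum_\beta c_\beta|\pi_\beta x|^{-1}$ with $c_\beta>0$. Replace it by $V_\epsilon=\sum_\beta c_\beta(|\pi_\beta x|^2+\epsilon^2)^{-1/2}$, and let $\phi(t)$ be the corresponding evolution of a Schwartz function $\phi$. The classical pseudoconformal identity reads
\[
\frac{d}{dt}\Big(\tfrac12\|(x-tp)\phi(t)\|^2+t^2\langle\phi(t),V_\epsilon\phi(t)\rangle\Big)=t\langle\phi(t),(2V_\epsilon+x\cdot\nabla V_\epsilon)\phi(t)\rangle.
\]
We have $2V_\epsilon+x\cdot\nabla V_\epsilon\leq V_\epsilon+C\epsilon\sum_\beta|\pi_\beta x|^{-2}$. By \eqref{kato}, the function $m(t)=t^2\langle\phi(t),V_\epsilon\phi(t)\rangle$ satisfies
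\[
m(t)\leq C_\phi(1+\epsilon t^2)+\int_1^tm(s)\,\frac{ds}{s},\qquad t\geq1.
\]
Gronwall's lemma gives $m(t)\leq C_\phi t(1+\epsilon t^2)$. Letting $\epsilon\to0$, by \eqref{stab} and Fatou's lemma, we get $\|V^{1/2}e^{-itH_0}\phi\|^2\leq C_\phi/t$. This concludes the proof.
\end{proof}

\section{Optimality of the rate}\label{opt}
For $\nu=3$, the bound \eqref{rate} cannot be improved, even for a fixed smooth initial state.

\begin{proposition}
Let $H=\frac12p^2-|x|^{-1}$ on $L^2(\R^3)$, $J=I_3$ and $E=\dot W$. For every $\psi\neq0$,
\[
\liminf_{T\to\infty}\ T\,\E\sup_{t\geq T}\|U(t)\psi-U_0(t)\Omega^*\psi\|^2>0 .
\]
\end{proposition}

\begin{proof}
We assume $\|\psi\|=1$ and fix $T_0\geq2$. Let $\phi=\Omega(T_0)^*\psi$, $u_0(t)=U_0(t)\phi$ and $D=D_{T_0}(U(T_0)\psi)$, so that $\|U(t)\psi-u_0(t)\|\leq D$ for $t\geq T_0$. The Duhamel formula holds for regularized potentials, and passes to the limit by \eqref{kato} for $u_0$ and dominated convergence. For $T\geq2T_0$, it gives
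\begin{align*}
\|(\Omega(2T)^*-\Omega(T)^*)\psi\|&\geq\Big|\int_T^{2T}\langle|x|^{-1}u_0(t),U(t)\psi\rangle\,dt\Big|\\
&\geq\int_T^{2T}\||x|^{-1/2}u_0\|^2dt-D\int_T^{2T}\||x|^{-1}u_0\|\,dt.
\end{align*}
The vector $a_{T_0,t}$ is Gaussian, independent of $\F_{T_0}$, with variance of order $t^3$. Hence $\E\||x|^{-1}u_0(t)\|^2\leq Ct^{-3}$. By Proposition \ref{inverse}, the last term has expectation at most $C\cR(T_0)T^{-1/2}$, with $C$ independent of $T_0$.

On the other hand, $\|\one_{|x|\leq t^{3/2}}e^{it\Delta/2}\phi\|\to1$ almost surely, and $p_0=\mathbb{P}(|a_{0,t}|\leq t^{3/2})>0$ does not depend on $t$. Thus $\E\||x|^{-1/2}u_0(t)\|^2\geq p_0t^{-3/2}/4$ for large $t$. Choosing $T_0$ large, we obtain $\E\|(\Omega(2T)^*-\Omega(T)^*)\psi\|\geq cT^{-1/2}$ for large $T$. Since this norm is at most $2\sup_{t\geq T}\|U(t)\psi-U_0(t)\Omega^*\psi\|$, the result follows.
\end{proof}

\section{Proof of Lemmas \ref{local}, \ref{flux}, \ref{spread} and \ref{overlap}}\label{app}
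In this section, $\psi$ is a Schwartz function with $\|\psi\|=1$.

\subsection{Proof of Lemma \ref{local}}
We use the following Strichartz estimates \cite[Theorems 1.2 and 10.1]{KT}, where $L^{6,2}$ is the Lorentz space:
\[
\|e^{it\Delta/2}f\|_{L^2(\R;L^{6,2}(\R^3))}\leq C\|f\|_{L^2(\R^3)},\qquad
\|e^{it\Delta/2}f\|_{L^3(\R;L^{6}(\R^2))}\leq C\|f\|_{L^2(\R^2)}.
\]
We have $|y|^{-1}\in L^{3,\infty}(\R^3)$ and $|y|^{-1/2}\in L^3(\R^2)+L^\infty(\R^2)$. By H\"older's inequality, these weights, centered at arbitrary moving points, map free solutions on a unit time interval boundedly into $L^2_{t,x}$. Being $L^2$ estimates, these bounds persist in the presence of additional free variables.

Let $u(t)=U(t,s)\psi$ and let $g$ be one of the weights in \eqref{kato}. The operator $G_{s,t}$ only moves its center. On an interval $I$ of length at most $1$, the Duhamel formula for \eqref{KH} and Minkowski's inequality thus give
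\[
\|gu\|_{L^2(I;L^2)}\leq C+C|I|^{1/2}\sum_\beta\|V_\beta u\|_{L^2(I;L^2)}.
\]
The last sum is finite. Taking $g=|x_\beta|^{-1}$ and $|I|$ small, we bound it by a constant. Adding up the intervals proves \eqref{kato}.

Let $V=\sum_\beta V_\beta(x_\beta)$. The Heisenberg equation for $p$ is
\[
U(r,t)^*pU(r,t)=p+J\int_t^rE(r')\,dr'-\int_t^rU(r',t)^*\nabla V\,U(r',t)\,dr'.
\]
Since $|\nabla V|\leq C\sum_\beta|x_\beta|^{-2}$, the last term has operator norm at most $CT$, by \eqref{kato} and duality. The left hand side is the derivative in $r$ of $U(r,t)^*xU(r,t)$, so that one more integration gives \eqref{moment}. The bound on $\E M_{s,T}^2$ is obvious in case (M), and follows from Doob's inequality in case (W).\qed

\subsection{Proof of Lemma \ref{flux}}
\paragraph{Proof of estimate \eqref{comm}.} Let $d=1/g_\epsilon$, which is $1$-Lipschitz. We have
\[
|V(y)-V(y')|\leq C|y-y'|\,g_\epsilon(y)g_\epsilon(y').
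\]
This follows from the bound on $\nabla V$ if $|y-y'|\leq\frac12\max(d(y),d(y'))$, and from the bound on $V$ otherwise. Writing $k(w)=\int\check k(\tau)e^{i\tau w}d\tau$, we get
\begin{equation}\label{transl}
k_v\phi'(x)=\int\check k(\tau)\phi'(x+\tau n/v)\,d\tau .
\end{equation}
Hence $|[V,k_v]\phi'(x)|\leq Cv^{-1}g_\epsilon(x_\alpha)\int|\tau\check k(\tau)|\,|g_\epsilon\phi'|(x+\tau n/v)\,d\tau$, and \eqref{comm} follows.

\paragraph{Proof of estimate \eqref{fluxeq}.} We use a positive commutator, as in the classical proofs of local smoothing. The case $k=1-\chi$ follows from the other one by dyadic summation. Splitting $k$, and changing $n$ into $-n$ if necessary, we may assume that $k$ is supported in $[2\kappa,1/\kappa]$ for some $\kappa>0$. Let $\theta_1$ be a real Schwartz function with $\theta_1(0)=1$, whose Fourier transform is supported in $[-\kappa,\kappa]$. For $z_0\in\R$, we set
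\[
\theta(z)=v^{1/2}\theta_1(v(z-z_0)),\qquad h(z)=\int_{-\infty}^z\theta^2,\qquad Q=k_vh(z)k_v.
\]
Then $\|Q\|\leq C$ and $i[\frac12p^2,Q]=k_v\theta w\theta k_v$. Let $u=U(t)\psi$. The frequencies of $\theta k_vu$ in the variable $z$ lie in $[\kappa v,Cv]$. By Bernstein's inequality,
\[
\langle u,i[\tfrac12p^2,Q]u\rangle\geq\kappa v\|\theta k_vu\|^2\geq c\,\|(\theta k_vu)|_{z=z_0}\|^2_{L^2(n^\perp)}=cv\,\|(k_vu)|_{z=z_0}\|_{L^2(n^\perp)}^2 .
\]
Next, $[V_\beta,Q]=[V_\beta,k_v]hk_v+k_vh[V_\beta,k_v]$. By \eqref{comm} with $\epsilon=0$, \eqref{transl} and \eqref{kato},
\[
\int_0^T|\langle u,[V_\beta,Q]u\rangle|\,dt\leq\frac Cv\int_0^T\||x_\beta|^{-1}u\|\,\||x_\beta|^{-1}k_vu\|\,dt\leq\frac{CT}v.
\]
Finally, the first and second commutators of $Q$ with the coordinates have norms at most $C/v$ and $C/v^2$. The field, including the It\^o correction in case (W), therefore contributes at most $C/v$ to the derivative of $\E\langle u,Qu\rangle$. Integrating this derivative, we find
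\[
v\,\E\int_0^T\|(k_vu)|_{z=z_0}\|_{L^2(n^\perp)}^2dt\leq C(1+T/v).
\]
We multiply by $|f(z_0)|^2$ and integrate in $z_0$.\qed

\subsection{Proof of Lemmas \ref{spread} and \ref{overlap}}
In case (M), both proofs use Pillet's form of the Feynman--Kac formula \cite{P1}, which we derive first. Changing $F$ on a $\mu$-null set, we may assume that it takes its values in $\cE$. Let $B$ be the generator of $P_t$ in $L^2(\mu)$. Centered elements of its domain are dense among centered functions, and $\cE$ has finite dimension. Hence there is a centered $\cE$-valued function $\Gamma$, with components in the domain of $B$, such that
\begin{equation}\label{corrector}
\int(\Gamma\cdot e)F\,d\mu=e\qquad\text{for all }e\in\cE.
\end{equation}

Let $y_t$ be an adapted, locally Lipschitz process in a separable Hilbert space $\mathcal K$. We assume that $\|y_t\|=1$ and that $\dot y_t$ has deterministic bounds on finite intervals. For $t\geq1$, we define $f_t,h_t\in L^2(\mu;\mathcal K)$ by
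\[
\int\varphi f_t\,d\mu=\E[\varphi(\xi_t)y_t],\qquad\int\varphi h_t\,d\mu=\E[\varphi(\xi_t)\dot y_t]
\]
for all bounded $\varphi$. This is possible, and $\|f_t\|\leq C$, because the law of $\xi_t$ is at most $C_1\mu$. By the Markov property, $f_t=P^*_{t-1}f_1+\int_1^tP_{t-r}^*h_r\,dr$. We write $f=f^0+f^\perp$, where $f^0=\int f\,d\mu=\E y$. On centered functions, $P_t^*$ has norm at most $e^{-\gamma t}$. The usual energy inequality for mild solutions thus gives, in the sense of distributions,
\begin{equation}\label{energy}
\frac d{dt}\|f\|^2\leq-2\gamma\|f^\perp\|^2+2\,\mathrm{Re}\langle h,f\rangle.
\end{equation}
We also have
\begin{equation}\label{moments}
\frac{d}{dt}f^0=\int h\,d\mu,\qquad\frac d{dt}\int\Gamma f\,d\mu=\int(B\Gamma)f^\perp d\mu+\int\Gamma h\,d\mu .
\end{equation}

\paragraph{Proof of Lemma \ref{spread}.} In case (W), $(t^{-3/2}a^\#_t,t^{-1/2}b^\#_t)$ has a fixed nondegenerate Gaussian law on $\cE^2$, and the result is clear.

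In case (M), we fix $\zeta,\eta\in\cE$ and set $\kappa(r)=\eta+(t-r)\zeta$ and $y_r=\exp(i\int_0^r\kappa\cdot F(\xi))$. Then $\E y_t$ is the characteristic function of $(a^\#_t,b^\#_t)$ at $(\zeta,\eta)$. Here $h=i(\kappa\cdot F)f$, so that $\mathrm{Re}\langle h,f\rangle=0$. With $m=\int\Gamma f\,d\mu$, \eqref{corrector} and \eqref{moments} give
\[
|m|\leq C\|f^\perp\|,\qquad|\dot f^0|\leq C|\kappa|\|f^\perp\|,\qquad|\dot m-i\kappa f^0|\leq C(1+|\kappa|)\|f^\perp\|.
\]
We now modify the norm, as is done in hypocoercivity \cite{DMS}. Let
\[
\vartheta=\frac{\kappa}{1+|\kappa|^2},\qquad\ell=\vartheta\cdot\kappa\in[0,1],\qquad I=\mathrm{Im}\big(\overline{f^0}\,\vartheta\cdot m\big).
\]
Since $|\vartheta|^2(1+|\kappa|)^2\leq2\ell$, Young's inequality gives
\[
\dot I\geq\tfrac12\ell|f^0|^2-C\|f^\perp\|^2-C|\dot\vartheta|\|f\|^2.
\]
For a small fixed $\epsilon>0$, the quantity $Q=\|f\|^2-\epsilon I$ is comparable to $\|f\|^2$. By \eqref{energy}, it satisfies $\dot Q\leq(-c\ell+C|\dot\vartheta|)Q$. As $\kappa$ is affine, $\int|\dot\vartheta|\leq C\int|\zeta|(1+|\kappa|^2)^{-1}\leq C$. Moreover, $|\kappa|\geq c(|\eta|+t|\zeta|)$ on a quarter of the interval $[0,t]$. Hence
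\[
|\E y_t|\leq Ce^{-c\int_0^t\ell}\leq Ce^{-c(t|\eta|^2+t^3|\zeta|^2)}+Ce^{-ct}.
\]
Let $Z$ be an independent integrable random vector in $\cE^2$, whose characteristic function is supported in the unit ball. For a small constant $c'>0$, Fourier inversion shows that $(a^\#_t,b^\#_t)+e^{-c't}Z$ has a density bounded by $Ct^{-2\nu}$. Likewise, taking $\eta=0$, its first component has a density bounded by $Ct^{-3\nu/2}$. Removing $e^{-c't}Z$ changes the expectation of $\Psi$ by at most $Ce^{-c't}\Lip\Psi$, and similarly for $\Phi$.\qed

\paragraph{Proof of Lemma \ref{overlap}.} Let $u=U(t)\psi$ and let $K$ be the rank one operator $|\phi\rangle\langle\phi|$. We fix a unit vector $e\in\cE$ and set $Z=Je\cdot x$. This linear form is nonzero, since the system has a driven pair. We claim that
\begin{equation}\label{kick}
\Big|\int_0^T\E\langle u,[Z,K]u\rangle\,dt\Big|\leq CT^{1/2}\|\phi\|\|\phi\|_* .
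\end{equation}

In case (W), the operator $\varrho=\E|u\rangle\langle u|$ has a Schwartz kernel and solves
\[
\dot\varrho=-i[H-JE_0\cdot x,\varrho]-\frac12\sum_{j=1}^3[Z_j,[Z_j,\varrho]],\qquad Z_j=J\Sigma e_j\cdot x,
\]
where $(e_j)$ is the canonical basis of $\R^3$. In the Hilbert--Schmidt norm, $\frac d{dt}\|\varrho\|^2=-\sum_j\|[Z_j,\varrho]\|^2$. Since $Z$ is a linear combination of the $Z_j$, we get $\int_0^\infty\|[Z,\varrho]\|^2dt\leq C$, and \eqref{kick} follows.

In case (M), we take for $\mathcal K$ the space of Hilbert--Schmidt operators and $y=|u\rangle\langle u|$. Let $H(t,\xi)=H-J(E_0(t)+F(\xi))\cdot x$. Then $f_t(\xi)$ has a Schwartz kernel and $h_t(\xi)=-i[H(t,\xi),f_t(\xi)]$. Thus $\mathrm{Re}\langle h,f\rangle=0$, and \eqref{energy} gives $\int_1^\infty\|f^\perp\|^2dt\leq C$. By Hardy's inequality, $[H(t,\xi),K]$ has Hilbert--Schmidt norm at most $C\|\phi\|\|\phi\|_*$. By \eqref{corrector}, $\int(\Gamma\cdot e)H(t,\xi)\,d\mu=-Z$. It then follows from \eqref{moments} that
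\[
\Big|\frac d{dt}\int(\Gamma\cdot e)\tr(Kf)\,d\mu+\tr\big(i[Z,K]f^0\big)\Big|\leq C\|\phi\|\|\phi\|_*\|f^\perp\|.
\]
We integrate on $[1,T]$. The boundary terms and the contribution of $[0,1]$ are at most $C\|\phi\|\|\phi\|_*$, which proves \eqref{kick}.

Now let $m(\tau)=\frac1T\int_0^T\E|\langle e^{i\tau Z}\phi,u\rangle|^2dt$. Applying \eqref{kick} to $e^{i\tau Z}\phi$, we get
\[
|m'(\tau)|\leq CT^{-1/2}\langle\tau\rangle^2\|\phi\|_*^2.
\]
By the Plancherel theorem in the variable $Z$ and the trace inequality,
\[
\int_\R m(\tau)\,d\tau\leq C\sup_{z}\|\phi|_{Z=z}\|_{L^2}^2\leq C\|\phi\|_*^2.
\]
Comparing $m(0)$ with its average over $[0,\Lambda]$, we find $m(0)\leq C(\Lambda^{-1}+\Lambda^3T^{-1/2})\|\phi\|_*^2$ for all $\Lambda\geq1$. We take $\Lambda=T^{1/8}$.\qed

\section{Conclusion}
Adding an arbitrarily weak noise to any bounded electric field makes the scattering of a Coulomb system almost surely complete, with a single channel in which all the particles separate. The convergence has a polynomial rate which depends neither on the initial state nor on the shape of the deterministic field. For linear polarization, the exponent that we obtain is small and we do not claim that it is optimal. The proof uses the growth like $t^{3/2}$ of the random displacement. It does not cover a noise whose time integral is stationary, and it does not settle the deterministic periodic problem.

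\end{document}
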